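# Simpson's Theory, Spectral Gap and Superrigidity of Complex Hyperbolic Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 300$ with $n+1$ prime. We prove that congruence lattices in $SU(n,1)$ coming from division algebras are superrigid for all representations of dimension at most $2^{n/20}$. We also extend Reznikov's theorem on ball quotient surfaces to higher dimensions, under a weaker divisibility hypothesis.

### Théorie de Simpson, trou spectral et superrigidité des réseaux hyperboliques complexes

**Résumé.** Pour $n\ge300$ et $n+1$ premier, les réseaux de congruence de $SU(n,1)$ issus d'algèbres à division sont superrigides jusqu'en dimension $2^{n/20}$.

**Version française abrégée.** Un grand trou spectral dans $L^2(\Gamma\backslash SU(n,1))$ force les champs de Higgs de rang modéré à être nilpotents. Il force ensuite certaines fonctions propres équivariantes à engendrer des modules de dimension finie, d'où la superrigidité. Sous des hypothèses purement cohomologiques, une formule de Bochner pour la dérivée schwarzienne permet aussi d'étendre un théorème de Reznikov. La conjecture de Rogawski reste ouverte.

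## 0. Main Theorem

Superrigidity holds for lattices of higher rank by Margulis, and for quaternionic and Cayley lattices by Corlette [C2] and Gromov–Schoen [GS]. It can fail in $G=SU(n,1)$, where some lattices are non-arithmetic [DM] and others have $b_1>0$. Rogawski proposed a class of lattices that should behave better.

**Conjecture.** A compact quotient $B^2/\Gamma$ with $b_1=0$ and Picard number one is arithmetic and comes from a division algebra.

Throughout, $n\ge2$, $\Gamma\subset G$ is a torsion-free cocompact lattice, and $X=B^n/\Gamma$. Let $\ell$ be the tautological line bundle, so that $\ell^{n+1}=K_X$. Let $k$ be the largest integer dividing $[\ell]$ in $NS(X)/\mathrm{tors}$. Call a representation *natural* if it is conjugate to the inclusion or its dual, twisted by a character.

Reznikov's theorem [R] states that, under the hypotheses of the conjecture and for $k=1$, a representation in $SL(3,\mathbb C)$ is natural or has compact closure. Klingler [K1] and Yeung [Y] treated the $p$-adic side. They obtained arithmeticity under a similar divisibility assumption, which covers fake projective planes.

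Let $D$ be a division algebra of degree $n+1$ over a CM field $E/F$, with an involution of the second kind. Suppose that its unitary group $\mathbf U$ is $U(n,1)$ at one real place and compact at the others. The torsion-free congruence subgroups of the special unitary group are the *Kottwitz lattices*. For $n+1$ prime, Klingler [K2], using work of Clozel, proved that their representations of dimension at most $n-1$ are rigid. This is the best range known to us, and it stops below the natural representation. We replace it by an exponential range, with no condition on $k$.

Let $\mu(\Gamma)$ be the spectral gap of the horizontal Laplacian on $L^2(\Gamma\backslash G)$, normalized as in §1. The tempered value is $n^2/4$.

**Main Theorem.** *Let $n\ge300$. Suppose that $n+1$ is prime and $\Gamma$ is a Kottwitz lattice or, more generally, that $\mu(\Gamma)\ge (n^2-1)/4$. Put $R=2^{n/20}$.*

1. *Every complex representation of $\Gamma$ of dimension at most $R$ is a direct sum of representations $V\otimes U$, where $V$ extends to $G$ and $U$ is unitary. In particular, a representation in $SL(n+1,\mathbb C)$ is natural or has compact closure.*
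2. *Every irreducible one is defined over the algebraic integers. It is a tensor product of a representation with finite image and of Galois conjugates of representations that extend to $G$.*
3. *$\Gamma$ is arithmetic.*

*For all sufficiently large $n$, the weaker hypothesis $\mu(\Gamma)\ge10n$ gives the same conclusions with $R=n+1$.*

Thus, in large dimension, every non-arithmetic cocompact lattice has $\mu(\Gamma)<10n$. The second theorem uses only cohomological hypotheses and includes surfaces. We write VHS for a polarized complex variation of Hodge structure.

**Theorem B.** *Let $n+1$ be an odd prime, and suppose that $H^{p,p}(X)\cap H^{2p}(X,\mathbb Q)=\mathbb Q[\ell]^p$ for all $p$.*

1. *Let $\rho:\Gamma\to SL(n+1,\mathbb C)$ underlie a VHS and be neither natural nor unitary. Then, up to duality, its Hodge numbers are $(1,n)$, and its Hodge line bundle has class $\tau[\ell]$ with $0<\tau\le 2/(n+1)$.*
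2. *If $k\le n/2$, every representation in $SL(n+1,\mathbb C)$ is natural or deforms to a unitary one, and $\Gamma$ is arithmetic.*
3. *If $n=2$ and $k=1$, every irreducible representation in $SL(4,\mathbb C)$ that underlies a VHS, in particular every rigid one, is unitary.*

For $n=2$ the condition $k\le n/2$ is Reznikov's. The reduction to a VHS, here as in [R], yields only a deformation to a unitary representation, and Theorem B claims no more. Part 1 sharpens the Milnor–Wood bound $\tau\le1$ (see [KM]).

We do not prove Rogawski's conjecture, nor the superrigidity of Kottwitz lattices in all ranks. Automorphic theory is used only in Proposition 2.3.

## 1. Computations with Higgs bundles

Give $B^n=G/K$ the Kähler form $-i\partial\bar\partial\log(1-|z|^2)$, so that $|z|=\tanh \operatorname{dist}(0,z)$. In a unitary frame, the curvature $[\nabla_a,\nabla_{\bar b}]$ equals $\delta_{ab}$ on $\ell$, and on $(1,0)$-forms
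$$[\nabla_a,\nabla_{\bar b}]\alpha_i=\delta_{ab}\alpha_i+\delta_{ib}\alpha_a. \tag{1}$$

Let $Z_1,\dots,Z_n$ be the commuting left-invariant fields on $G$ that lift $\partial/\partial z_i$ at $0$. They span $\mathfrak p^+$. Put
$$L=\tfrac12\sum_a(Z_a\bar Z_a+\bar Z_aZ_a).$$
On functions on $B^n$ this is $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. We give $\Gamma\backslash G$ total mass one, and define $\mu(\Gamma)$ as the bottom of the spectrum of $-L$ on functions of mean zero. Fix $0<\mu\le\mu(\Gamma)$. The $K$-module $S^d\mathfrak p^+$ is irreducible, of dimension $D_d=\binom{n+d-1}{d}$.

The operator $P_t=e^{tL}$ is right convolution by a probability measure $m_t$ on $G$. Put $|h|=\operatorname{dist}(0,h0)$ and $u=(1-|z|^2)^{-1}$. For $\kappa\ge0$ we have $\Delta u^\kappa=\kappa(n+\kappa|z|^2)u^\kappa$. Since $e^{2|h|}\le4u(h0)$, it follows that
$$\int e^{2\kappa|h|}\,dm_t(h)\le4^\kappa e^{t\kappa(n+\kappa)}. \tag{2}$$

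An irreducible representation $\rho$ of dimension $r$ carries a harmonic metric [C1], [S]. The flat connection is then $\nabla+\theta+\theta^*$, where $\theta$ is holomorphic, $[\theta_a,\theta_b]=0$, and $[\nabla_a,\nabla_{\bar b}]=-[\theta_a,\theta_b^*]$.

The first lemma is a version with coefficients of the vanishing of symmetric differentials in [K2]. It rests on the fact that a matrix of small rank is far from scalar. Positivity for products of automorphic forms is used in a related way in [KMP].

**1.1. Lemma.** *If $m(n+1)<\mu(1-r^2/D_m)$, then $\theta(v)^m=0$ for every tangent vector $v$.*

*Proof.* Regard $s=\theta^m$ as a holomorphic section of $S^m\Omega^1\otimes\operatorname{End}\rho$. Let $s_I$ be its components in an orthonormal basis of $S^m\mathfrak p^+$. They commute with every $\theta_a$, so
$$\sum_a\nabla_{\bar a}\nabla_as_I=-m(n+1)s_I+\sum_a\operatorname{ad}\theta_a\operatorname{ad}\theta_a^*\,s_I .$$
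The Gram matrix $b=(\langle s_I,s_J\rangle)$ is a function on $\Gamma\backslash G$. It satisfies $Lb=P-m(n+1)b$, where
$$P_{IJ}=\sum_a\langle\nabla_as_I,\nabla_as_J\rangle+\sum_a\langle[\theta_a^*,s_I],[\theta_a^*,s_J]\rangle$$
is positive semidefinite. Let $b_0$ be the mean of $b$. Since $\operatorname{tr}(Pb)\ge0$,
$$\mu\|b-b_0\|^2\le-\langle Lb,b\rangle\le m(n+1)\|b\|^2 .$$
By Schur's lemma $b_0$ is scalar. As $b$ has rank at most $r^2$,
$$\|b_0\|^2=\frac1{D_m}\Big(\int\operatorname{tr}b\Big)^2\le\frac{r^2}{D_m}\|b\|^2. \tag{3}$$
The hypothesis now forces $b=0$. ∎

Say that a representation $W$ has *distortion* $\kappa$ if it has a $\Gamma$-equivariant smooth family of Hermitian norms $|\cdot|_x$, $x\in B^n$, with $|\xi|_x\le e^{\kappa\operatorname{dist}(x,y)}|\xi|_y$.

Next comes a Schwarz lemma for nilpotent Higgs fields (compare [Li]). We need a bound in operator norm that is independent of the rank.

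**1.2. Lemma.** *If $\theta(v)^m=0$ for all $v$, then $\|\theta(v)\|^2\le m(m-1)/2$ for unit vectors $v$. Hence $\rho$ has distortion $\sqrt{2m(m-1)}$, and $|\det\rho|=1$.*

*Proof.* Let $a_j$ be the maximum of the operator norm $\|\theta(v)^j\|$ over unit vectors $v$ on $X$, with $a_0=1$. Suppose that $j\ge1$ and $a_j>0$. Restrict to the complex geodesic tangent to a maximizing $v$, and write $\theta=A(z)\,dz$ there. At $z=0$ choose unit vectors with $A^jx=a_jy$ and $A^{*j}y=a_jx$.

Extend $x$ and $\eta=\langle\cdot,y\rangle$ to holomorphic sections whose covariant derivatives vanish at $0$. The function
$$\log|\eta(A^jx)|^2-\log|x|^2-\log|\eta|^2+2j\log(1-|z|^2)$$
has a maximum at $0$, and its first term is harmonic. Therefore
$$|Ax|^2-|A^*x|^2+|A^*y|^2-|Ay|^2\le2j .$$
Both $|Ax|$ and $|A^*y|$ are at least $a_j/a_{j-1}$. Both $|Ay|$ and $|A^*x|$ are at most $a_{j+1}/a_j$. Thus
$$(a_j/a_{j-1})^2-(a_{j+1}/a_j)^2\le j .$$
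Summing over the $j\ge 1$ with $a_j>0$, all of which are less than $m$, gives the bound on $a_1^2$.

Along a unit speed geodesic, the logarithm of the norm of a flat section has derivative at most $2a_1$ in absolute value. This gives the distortion. Finally $\operatorname{tr}\theta=0$, so the metric on the determinant is flat. ∎

**1.3. Lemma.** *Let $W$ have dimension at most $N$ and distortion $\kappa$. Suppose that for some $d\ge1$ and $t>0$,*
$$4^\kappa\, e^{t(2d^2+(n-1)d+\kappa(n+\kappa))}\Big(e^{-\mu t}+\frac N{D_d}\Big)<1. \tag{4}$$
*Let $f:B^n\to W$ satisfy $\Delta f=\lambda f$ with $\lambda\ge0$, and suppose that $f(\gamma x)-\gamma f(x)$ is independent of $x$ for each $\gamma\in\Gamma$. Then the right translates of $f$, viewed as a function on $G$, span a finite-dimensional space.*

*Proof.* Define $s(g):S^d\mathfrak p^+\to W$ by
$$Z_{i_1}\cdots Z_{i_d}\longmapsto(Z_{i_1}\cdots Z_{i_d}f)(g).$$
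Then $s(\gamma g)=\gamma s(g)$, and $s$ is $K$-equivariant on the right.

In terms of the matrix units of $\mathfrak{gl}_{n+1}$, the Casimir element is $L+\frac12\big(E_{00}^2+\sum_{i,j\ge1}E_{ij}E_{ji}\big)$. It acts on $f$, hence on $s$, by $\lambda$. Its second summand acts on $S^d\mathfrak p^+$ by $c=d^2+(n-1)d/2$. So $Ls=(\lambda-c)s$. By cocompactness, $s$ and its derivatives grow at most exponentially. Itô's formula and (2) then give
$$s(g)=e^{(c-\lambda)t}\int s(gh)\,dm_t(h). \tag{5}$$

Put $b(g)=(s(g)^*s(g))^{1/2}$, where the adjoint is taken for $|\cdot|_{g0}$. This is a continuous function on $\Gamma\backslash G$ whose values are positive semidefinite of rank at most $N$. Write $b=b(g)$ and $b'=b(gh)$. Polar decomposition and Hölder's inequality for the Schatten norms, with exponents $4,2,4$, give
$$|\langle s(gh),s(g)\rangle_{g0}|\le e^{\kappa|h|}\|b'b\|_1\le e^{\kappa|h|}\big(\|b'\|_2\|b\|_2\big)^{1/2}(\operatorname{tr}b'b)^{1/2}.$$
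Pair (5) with $s(g)$, integrate over $\Gamma\backslash G$, and apply Cauchy–Schwarz. With $L^2$ norms, we obtain
$$\|b\|^4\le e^{2ct}\Big(\int e^{2\kappa|h|}dm_t\Big)\,\|b\|^2\,\langle P_tb,b\rangle .$$
The spectral gap and the argument for (3) give $\langle P_tb,b\rangle\le(e^{-\mu t}+N/D_d)\|b\|^2$. By (2) and (4), $b=0$.

Thus $S^d\mathfrak p^+$ kills $f$, and by the same argument so does $S^d\mathfrak p^-$. Both $\mathfrak p^\pm$ therefore act locally nilpotently on $U(\mathfrak g)f=S(\mathfrak p^-)S(\mathfrak p^+)f$, so this space is finite-dimensional. It is stable under right translation because $f$ is real analytic. ∎

The last lemma is a case of the unitarity bound for highest weight modules [EHW]. It is needed only for Theorem B. The subscript $0$ denotes the trace-free part.

**1.4. Lemma.** *Let $M$ be a line bundle of real class $q[\ell]$. If $(S^j\Omega^1\otimes T)_0\otimes M$ has a nonzero holomorphic section, then $q\ge n+1-j$.*

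*Proof.* By the $\partial\bar\partial$-lemma, $M$ has a metric of curvature $q\delta_{ab}$. Let $s=(s^a_I)$ be the section. By (1), its dual formula, and trace-freeness,
$$\sum_a[\nabla_a,\nabla_{\bar b}]s^a_I=(q-(n+1)+j)\,s^b_I .$$
Integration by parts gives $\|\sum_a\nabla_as^a\|^2=(q-n-1+j)\|s\|^2$. ∎

## 2. Proof of the Main Theorem

**2.1. Proposition.** *Let $R\ge n+1$. Suppose that $m(n+1)<\mu(1-R^2/D_m)$ for some $m\ge1$, and that (4) holds for some $d,t$ with $N=R^2$ and $\kappa=2\sqrt{2m(m-1)}$. Then conclusions 1–3 hold for this $R$.*

*Proof.* Let $U_1,U_2$ be irreducible of dimension at most $R$. By Lemmas 1.1 and 1.2, Lemma 1.3 applies to $\operatorname{Hom}(U_1,U_2)$ and to the space of sesquilinear forms on $U_1$.

**Case 1: irreducible representations.** Let $\rho$ be irreducible of dimension $r\le R$. Let $H$ be the real Zariski closure of its graph in $G\times GL(r,\mathbb C)$. It is reductive, and it maps onto $G$ by Borel density. Call the kernel $H_0$.

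The Lie algebra of $H_0$ has a unique complementary ideal, isomorphic to $\mathfrak{su}(n,1)$. Every finite-dimensional representation of this algebra integrates to $G$. Hence $H\cong G\times H_0$, and $\rho=V\otimes U$ with $V$ and $U$ irreducible representations of $G$ and $H_0$ respectively. We show that $U$ is unitary.

Consider the Banach space of continuous equivariant maps from $B^n$ to the Hermitian forms on $U$. By (2), for large $\beta$ the operator
$$T=\beta\int_0^\infty e^{-\beta t}P_t\,dt=\beta(\beta-\Delta)^{-1}$$
is bounded on this space. It is compact by elliptic regularity, and it preserves the cone of positive semidefinite maps.

Since $|\det U|=1$, the determinant of such a map is a function on $X$. As $\det^{1/\dim U}$ is concave, $T$ does not decrease the minimum of this function. The spectral radius of $T$ is therefore at least $1$. The Krein–Rutman theorem gives a nonzero positive semidefinite equivariant map $Q$ with $\Delta Q=\lambda Q$ and $\lambda\ge0$.

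By Lemma 1.3, $Q$ generates a finite-dimensional $G$-module $\mathcal M$ of functions on $G$. Evaluation at the identity is a $\Gamma$-equivariant map from $\mathcal M$ to the sesquilinear forms on $U$. By Zariski density it is equivariant under $G\times H_0$. Since $G$ acts trivially on the target, $Q$ is constant. Thus $Q$ is a nonzero invariant semidefinite form, and it is definite because $U$ is irreducible.

**Case 2: extensions.** We show that $H^1(\Gamma,W)=0$ for $W=\operatorname{Hom}(U_1,U_2)$.

Let $f$ be as in Lemma 1.3 with $\lambda=0$. It generates a finite-dimensional $G$-module killed by the Casimir element. Such a module is trivial, so $f$ is constant. It therefore suffices to find, for each cocycle $c$, a harmonic $f$ with $f(\gamma x)=\gamma f(x)+c(\gamma)$.

The representation $W$ is semisimple, so $W=W^\Gamma\oplus W'$. On $W^\Gamma$, Hodge theory provides $f$. On equivariant $W'$-valued functions, $\Delta$ is elliptic of index zero. It is injective by the previous paragraph, hence surjective. So any smooth solution of $f(\gamma x)=\gamma f(x)+c(\gamma)$ can be corrected to a harmonic one.

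All representations of dimension at most $R$ are therefore semisimple. With Case 1, this proves conclusion 1.

**Galois conjugates.** By Case 2, $b_1(\Gamma)=0$, and every irreducible $\rho$ in our range has finite determinant and satisfies $H^1(\Gamma,\operatorname{End}\rho)=0$. On a smooth projective variety, such a local system is defined over a ring of algebraic integers [EG].

If all $\operatorname{Aut}(\mathbb C)$-conjugates of $\rho$ are unitary, its image is thus finite. Otherwise some conjugate is $V\otimes U$ with $V$ nontrivial. Induction on the dimension proves conclusion 2.

Finally, each conjugate of the inclusion is natural or unitary. So each nonidentity embedding of the adjoint trace field makes the adjoint representation unitary. The adjoint traces are algebraic integers. These two properties characterize arithmeticity [DM, §12]. ∎

**2.2. The constants.** Let $n\ge300$, $\mu=(n^2-1)/4$ and $R=2^{n/20}$. Take
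$$m=\lceil n/64\rceil,\qquad d=\lceil n/10\rceil,\qquad t=1/n .$$
From $D_j\ge n^j/j!$ we get $\log D_j\ge j(1+\log(n/j))-1-\frac12\log j$. Hence
$$\log R^2<0.0694n,\qquad \log D_m\ge0.0806n-1-\tfrac12\log m,\qquad \log D_d\ge0.3302n-1-\tfrac12\log d .$$
It follows that $R^2/D_m\le\frac12$ and $R^2/D_d\le e^{-n/4}$. The first hypothesis of Proposition 2.1 holds because $m<(n-1)/8$.

Moreover $d\le0.104n$ and $\kappa\le2\sqrt2\,(n/64+\frac12)\le0.049n$. The logarithm of the left side of (4) is therefore at most
$$0.245n+\log2-\frac n4+\frac1{4n}<0 .$$

For $\mu=10n$ and $R=n+1$, take $m=d=3$ and $t=t_0/n$. Then $\kappa<6.93$ and $R^2/D_3=O(1/n)$, so the first hypothesis holds for large $n$. As $n\to\infty$, the left side of (4) has a limit at most $4^7e^{-0.07t_0}$. This is less than $1$ for large $t_0$.

It remains to establish the spectral gap of Kottwitz lattices. We deduce it from the stable trace formula, using Kottwitz's observation that these groups have no endoscopy [Ko].

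**2.3. Proposition.** *If $n+1$ is an odd prime and $\Gamma$ is a Kottwitz lattice, then $\mu(\Gamma)\ge(n^2-1)/4$.*

*Proof.* We use the following results.

(a) The trace of a test function $\phi$ on $L^2(\mathbf U(F)\backslash\mathbf U(\mathbb A_F))$ is a linear combination of stable distributions $S^H(\phi^H)$ [A]. Here $H$ is the quasi-split form $\mathbf U^*$ or a product $U(a)\times U(b)$ with $a+b=n+1$ and $ab\ne0$. The identity holds separately for each system of Satake parameters (see [KMSW, Chapter 3]).

(b) The part of $S^{\mathbf U^*}$ with given Satake parameters is zero or a multiple of $\prod_w\phi_w(\psi_w)$ [M, Theorem 5.1.2]. Here $\psi=\boxplus\,\Pi_i\boxtimes[m_i]$ has those parameters, $\Pi_i$ is unitary cuspidal on $GL(n_i,\mathbb A_E)$, and $\sum n_im_i=n+1$. At a split place, $\phi_w(\psi_w)$ is the character of the representation induced from the corresponding Speh representations.

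(c) Let $\psi=\Pi$ be cuspidal and let $w$ be real. As a distribution on $\mathbf U(F_w)$, the factor $\phi_w(\psi_w)$ is, up to sign, the sum of the characters of the standard modules whose parameter has base change $\Pi_w$ [M], [Sh]. The sum may be empty. Since $\Pi_w$ is unitary and generic, it is induced from characters of absolute value $(z\bar z)^{\nu_i}$ with $|\nu_i|<\frac12$ [V].

The results of [A] and [M] rely on weighted fundamental lemmas and auxiliary statements that are supplied in the preprints [HD] and [AGIKMS].

Every irreducible constituent of $L^2(\Gamma\backslash G)$ is the restriction of the $U(n,1)$-component of an automorphic representation $\pi$ of $\mathbf U$. Since $D$ has prime degree, there is a split place $v$ at which $\mathbf U(F_v)$ is the multiplicative group of a division algebra. Its regular elements have irreducible characteristic polynomials. Hence $\phi_v^H=0$ for $H\ne\mathbf U^*$. Also $\phi_v(\psi_v)=0$ if $\psi$ has more than one summand, because a properly induced character vanishes on elliptic regular elements.

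Summing over the $\pi'$ that have the same Satake parameters as $\pi$, we find
$$\sum_{\pi'}\operatorname{mult}(\pi')\operatorname{tr}\pi'(\phi)=\text{const}\cdot\prod_w\phi_w(\psi_w),\qquad \psi=\Pi\boxtimes[j].$$
Since $j$ divides $n+1$, either $j=n+1$ or $j=1$. If $j=n+1$, then $\pi$ is one-dimensional at almost all split places. By strong approximation it is trivial on $G$.

Suppose that $j=1$. At the finite places, take for $\phi$ the characteristic function of a small compact open subgroup. The left side becomes a nonnegative combination of irreducible archimedean characters in which $\pi_\infty$ occurs. By linear independence of characters, $\pi_\infty$ is a constituent of a standard module from (c).

The $U(n,1)$-component of $\pi$ is therefore tempered, or a constituent of a principal series with real exponent $0<\nu<\frac12$. In either case its $K$-finite matrix coefficients are $O(\varphi_\nu)$ for some $0\le\nu<\frac12$. Here $\varphi_\nu$ is the positive spherical function with $\Delta\varphi_\nu=(\nu^2-n^2/4)\varphi_\nu$. For $K$-finite $\xi$, this gives
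$$\langle P_t\xi,\xi\rangle=O\big(e^{-t(n^2/4-\nu^2)}\big).$$
By the spectral theorem, $-L\ge(n^2-1)/4$ on this representation. ∎

This completes the proof of the Main Theorem.

## 3. Proof of Theorem B

**Part 1.** Let $\mathcal E^p$ be the Hodge bundles. Their total Chern classes are $f_p([\ell])$, where $f_p\in\mathbb Q[x]$ has degree at most $\operatorname{rank}\mathcal E^p$. We use a factorization argument of Tango [T]. Flatness gives
$$\prod_pf_p(x)=1-\beta x^{n+1},\qquad \beta\in\mathbb Q .$$
If $\beta=0$, all $\mathcal E^p$ have degree zero. Then $\theta=0$ and $\rho$ is unitary, which is excluded.

So $\beta\ne0$ and $\deg f_p=\operatorname{rank}\mathcal E^p$ for each $p$. Since $n+1$ is prime, the only possible proper factorization of $1-\beta x^{n+1}$ over $\mathbb Q$ has irreducible factors of degrees $1$ and $n$. Up to duality, the top Hodge bundle is thus a line bundle of class $\tau[\ell]$ with $\tau>0$, and the period map is a holomorphic map $f:B^n\to B^n$.

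The pullback of the Kähler form has $\tau$ times the Kähler class. Hence $J=\det df$ is not identically zero. It is a section of a line bundle $M$ of class $(n+1)(1-\tau)[\ell]$.

Let $\Sigma$ be the trace-free part of $(df)^{-1}\partial_i\partial_jf$ in affine coordinates. This is the Schwarzian derivative. It is a tensor under projective changes of coordinates in source and target, and it vanishes only for projective maps [MM]. The product $J\Sigma$ is a holomorphic section of $(S^2\Omega^1\otimes T)_0\otimes M$ on $X$.

If $\Sigma=0$, then $f$ is projective and $\rho$ is natural, which is excluded. So Lemma 1.4 gives $(n+1)(1-\tau)\ge n-1$, that is, $\tau\le2/(n+1)$.

**Part 2.** In Part 1, $k\tau$ is a positive integer, so $k\ge(n+1)/2$. For $k\le n/2$, every VHS in $SL(n+1,\mathbb C)$ is therefore natural or unitary.

Every representation deforms to one underlying a VHS, and rigid irreducible ones already underlie a VHS [S]. A natural representation is irreducible and infinitesimally rigid [W], so its conjugacy class is open and closed in the representation variety. This proves the first assertion. The Galois conjugates of the inclusion are rigid, hence natural or unitary. Arithmeticity follows as in Proposition 2.1.

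**Part 3.** Define integer degrees by $c_1(\mathcal F)=(\deg\mathcal F)[\ell]$. On a surface, $S^j\Omega^1\cong(S^{j-1}\Omega^1\otimes T)_0\otimes K_X$. Lemma 1.4 therefore reads
$$H^0(S^j\Omega^1\otimes M)\ne0\ \Longrightarrow\ \deg M\ge1-j\qquad(j\ge1). \tag{6}$$
Suppose that the VHS is not unitary. Its Higgs bundle is stable, so the top Hodge bundle has degree at least $1$ and the bottom one has degree at most $-1$.

If a Hodge bundle $N$ is a line bundle of positive degree, then $\theta^2N\ne0$. Otherwise $N\oplus\theta(T\otimes N)$ is a proper invariant subsheaf. Its degree is $\deg N$, at least $2\deg N$ by (6), or $3\deg N-3$, according as the image has rank $0$, $1$ or $2$. Each possibility contradicts stability.

**Case 1: the top or bottom Hodge bundle is a line bundle.** By duality, assume it is the top one. If the next is also a line bundle, it has positive degree by (6). The previous remark then forces type $(1,1,1,1)$. By (6) all four degrees are positive, which is impossible. Otherwise the type is $(1,2,1)$, and $\theta^2\ne0$ contradicts (6) with $j=2$.

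**Case 2: type $(2,2)$.** Write the Higgs bundle as $A\oplus A'$, with $\deg A=a\ge1$. By (6), the determinant of $\theta(v):A\to A'$ vanishes identically. A linear space of matrices of rank at most one has a common kernel or a common image. By duality, assume that $\theta(A)\subset\Omega^1\otimes N$ for a saturated line subsheaf $N\subset A'$. Stability gives $\deg N\le-a-1$.

If $A\to\Omega^1\otimes N$ is generically injective, then $a\le3+2\deg N\le1-2a$, which is impossible. Otherwise its kernel has negative degree. Its image is then a rank one sheaf of degree greater than $a$, hence greater than $\deg N$. This contradicts (6) with $j=1$. ∎
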